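\documentclass[aps,prd,onecolumn,nofootinbib]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\Lie}{\pounds}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Existence of linearly stable magnetized stars in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Einstein equations coupled to ideal magnetohydrodynamics
have static stellar solutions with mixed poloidal-toroidal fields that are
linearly stable. They are obtained by weakly magnetizing a spherical gaseous
star that is stably stratified and radially stable, with no further
restriction on its compactness. The field equations are solved exactly, and
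the spacetimes are not circular. The energy of the perturbations is shown to
be coercive modulo gauge, with no symmetry imposed and with the metric
perturbations included. The toroidal field may carry a fraction of the
magnetic energy arbitrarily close to one. On such a background, every
perturbative model of Yoshida, Kiuchi, and Shibata with a nodeless flux
function is a limit of these stable stars. This includes higher-order models
that were conjectured to be unstable.
\end{abstract}

\maketitle

\section{Introduction}

Neutron stars keep their magnetic fields for a very large number of Alfv\'en
crossing times. A model of such a star should therefore be an equilibrium of
general relativistic magnetohydrodynamics, and it should be stable.

Equilibria with mixed poloidal-toroidal fields go back to
Prendergast~\cite{prendergast}. In general relativity, Bocquet et
al.~\cite{bocquet} computed stars with poloidal fields, and Kiuchi and
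Yoshida~\cite{ky} stars with toroidal fields. Mixed fields are harder because
the spacetime is not circular. Ioka and Sasaki~\cite{is} treated them as
perturbations of a spherical star. Yoshida, Kiuchi, and Shibata~\cite{yks}
(hereafter YKS) added stable stratification to those models, and
Yoshida~\cite{y19} obtained perturbative models dominated by the toroidal
field. Ury\=u et al.~\cite{uryu} solved the full equations numerically.
Existence theorems were proved by Federbush et al.~\cite{fls} and Jang et
al.~\cite{jsw}, for Newtonian stars with poloidal fields.

Less is known about stability. Purely toroidal and purely poloidal fields are
unstable~\cite{tayler,gusakov}. Newtonian simulations of stratified stars
relax to long-lived mixed fields~\cite{braithwaite,tuna}. On the analytic
side, Gruzinov~\cite{gruzinov} gave a helicity argument for the stability of
an incompressible Newtonian star made of two layers. Duez and
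Mathis~\cite{duez} obtained Prendergast-type fields as constrained extrema of
the energy, and Akg\"un et al.~\cite{akgun} studied particular classes of
displacements. In general relativity the evidence comes from simulations.
Tsokaros et al.~\cite{tsokaros} found instabilities in self-consistent
mixed-field equilibria, and Li et al.~\cite{li} found quasistationary states
after a rearrangement of the field. YKS expected their models to be more
stable than earlier ones but did not analyze their perturbations. They
conjectured that only the lowest eigensolution can be stable. To our
knowledge, neither existence nor stability has been proved for any
relativistic star with a mixed field.

In this paper we prove both. The physical mechanism is familiar: helicity is
conserved~\cite{woltjer}, and stratification suppresses radial
motion~\cite{reisenegger}. Tuna et al.~\cite{tuna} pointed out that horizontal
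incompressible motions also conserve the energy of the radial field. Our
magnetic inequality combines these two constraints. Section~\ref{sec:basic}
gives the basic equations and Sec.~\ref{sec:thm} states the theorem.
Section~\ref{sec:ineq} derives two inequalities on the spherical star. The
exact solutions are constructed in Sec.~\ref{sec:exist} and shown to be stable
in Sec.~\ref{sec:stab}. Section~\ref{sec:ex} gives examples and returns to the
conjecture of YKS.

We set $G=c=1$ and normalize the magnetic energy density to $B^2/2$. The
letters $c$ and $C$ denote positive constants. The space $\dot H^1$ is the
completion of $C_c^\infty(\mathbb R^3)$ in the norm $\|\partial k\|_{L^2}$.

\section{Basic equations for static stars and their perturbations}
\label{sec:basic}

\subsection{Equilibrium}

We consider static spacetimes
\begin{equation}
\bg=-V^2dt^2+g,\qquad V=e^\nu ,
\end{equation}
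where $g$ is an asymptotically flat metric on $\mathbb R^3$ with volume form
$dv$, scalar curvature $\mathcal R$, and ADM mass $M$. The fluid is at rest.
It has total energy density $\mu$, pressure $P$, and adiabatic index $\Gamma$,
and we put $w=\mu+P$ and $\Pi=\Gamma P$. The Faraday tensor is a closed
spatial two-form $F=i_Bdv$. Euler's equation reads
\begin{equation}
dP+w\,d\nu=f,\qquad f=V^{-1}(J\times B)^\flat,\qquad J=\curl(VB).
\label{euler}
\end{equation}
This equation and the Einstein equations say that
\begin{equation}
I=M-\int V\Bigl(\frac{\mathcal R}{16\pi}-\mu-\frac{B^2}{2}\Bigr)dv
\end{equation}
is stationary under variations of $g$ and $V$, and under displacements that
drag the baryons, the specific entropy, and $F$.

Suppose that $\eta=\partial_\varphi$ is a symmetry and that, for a constant
$L$,
\begin{equation}
i_\eta F=-d\Psi,\qquad V\,B\cdot\eta=L\Psi .
\label{ansatz}
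\end{equation}
Cartan's formula gives $i_\eta i_Jdv=-d(VB\cdot\eta)=L\,i_\eta i_Bdv$. Hence
there is a function $j$ such that
\begin{equation}
J=LB-j\eta,\qquad f=-V^{-1}j\,d\Psi .
\label{current}
\end{equation}

\subsection{Energy of the perturbations}

A perturbation is described by $k=\delta g\in\dot H^1$ and a displacement
$\xi\in H^1$ of the fluid. We write
\begin{equation}
\Theta=\dvg\xi+\tfrac12\tr k,\qquad Y=\xi(\nu),\qquad Q=\curl(\xi\times B).
\end{equation}
The perturbation must satisfy the linearized Hamiltonian constraint
\begin{equation}
\frac{\delta\mathcal R}{16\pi}=-w\Theta-\xi(\mu)+B\cdot Q
+\tfrac12k(B,B)-\tfrac12B^2\tr k .
\label{constraint}
\end{equation}

Let $U(k,\xi)$ be the second-order term of $I$ at fixed $V$. Let $G(k)$ be the
second-order term of
\begin{equation}
M-\int V\Bigl(\frac{\mathcal R}{16\pi}+P\Bigr)dv
\label{defG}
\end{equation}
with the functions $V$ and $P$ held fixed. It extends continuously from
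compactly supported $k$ to $\dot H^1$. The matter part of $I$ has the first
variation
\[
\int V\bigl[(dP+w\,d\nu-f)(\xi)-\tfrac12T^{ij}k_{ij}\bigr]dv,\qquad
T^{ij}=(P+\tfrac12B^2)g^{ij}-B^iB^j .
\]
We vary it once more, using $\delta P=-\Pi\Theta-\xi(P)$,
$\delta\mu=-w\Theta-\xi(\mu)$, and Eq.~(\ref{euler}). After an integration by
parts we obtain
\begin{align}
2U={}&2G(k)+\int V\bigl[\Pi\Theta^2-2w\Theta Y-Y\xi(\mu)\bigr]dv
+\int\bigl[V|Q|^2-\xi\cdot(J\times Q)\bigr]dv\nonumber\\
&+\int V\Bigl[f(\xi)\bigl(\Theta+\tfrac12\tr k\bigr)+2k(B,Q)
-\bigl(B\cdot Q+\tfrac12k(B,B)\bigr)\tr k
+B^2\bigl(\tfrac18(\tr k)^2+\tfrac14|k|^2\bigr)\Bigr]dv .
\label{U}
\end{align}

Let $\mathcal X$ be the space of vector fields with $\partial X\in\dot H^1$,
normed by $\|\partial^2X\|_{L^2}+|X(0)|$. A gauge transformation is the map
$(k,\xi)\mapsto(k+\Lie_Xg,\xi-X)$, where $X$ is an element of $\mathcal X$
plus a rigid rotation. The Hessian of $I$ annihilates pure gauge variations,
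and $\delta V$ drops out of it when Eq.~(\ref{constraint}) holds. Thus $U$ is
gauge invariant.

The link with dynamics is the energy
principle~\cite{bernstein,friedman,wald}. The time-dependent equations follow
from the Einstein--Hilbert action with matter Lagrangian
$-\mu-F_{ab}F^{ab}/4$, the matter being varied by dragging as above. In $3+1$
form, the second-order Lagrangian is $\mathcal K-U$ plus $\delta V$ times the
constraint, where
\begin{equation}
\mathcal K=\int V\Bigl[\frac{|K|^2-(\tr K)^2}{16\pi}
+\frac{w|v|^2+|v\times B|^2}{2}\Bigr]dv .
\end{equation}
Here $K$ is the perturbed extrinsic curvature and $v$ is the fluid velocity
relative to the normal observers. Both are linear in $\partial_tk$,
$\partial_t\xi$, and the shift. The Lagrangian does not depend on $t$, and the
lapse and shift carry no time derivatives. The canonical energy $\mathcal K+U$
is therefore conserved for solutions with enough regularity and decay to
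integrate by parts.

A change of slicing $t\to t+T$ leaves $k$ and $\xi$ unchanged and alters
$\tr K$ by $\pm V^{-1}\dvg(V^2\nabla T)$. We may thus take $\tr K=0$, and then
$\mathcal K\ge0$. Stability is reduced to a lower bound on $U$. Our fields
vanish near the stellar surface, so exterior electromagnetic waves decouple at
linear order.

\section{Magnetic fields around a spherical star and the main result}
\label{sec:thm}

\subsection{The spherical star}

The background is a regular solution of the TOV equations of finite radius
$R$, with
\begin{equation}
g_0=e^{2\lambda}dr^2+r^2d\Omega^2=\Phi^2(dx^2+dy^2+dz^2),\qquad
e^{-2\lambda}=1-2m/r .
\end{equation}
Function spaces refer to the isotropic coordinates $\mathbf x=(x,y,z)$, and
$\varpi^2=x^2+y^2$. Since $\nu_0(r)$ increases, we can regard the background
quantities as functions $P_0(\nu)$, $\mu_0(\nu)$, and $\Pi_0(\nu)$, with
$P_0'=-w_0$. We continue them smoothly a little below $\nu_0(0)$ and define
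\begin{equation}
\sigma=-\frac{d\mu_0}{d\nu},\qquad \cN=\sigma-\frac{w_0^2}{\Pi_0}.
\end{equation}
In a nonspherical star these functions are evaluated at
$\hat\nu=\nu-\nu(0)+\nu_0(0)$. Perturbations are measured by
\begin{equation}
\|(k,\xi)\|^2=\int\bigl(|\partial k|^2+\Pi\Theta^2+\sigma Y^2+|Q|^2\bigr)d^3x .
\label{norm}
\end{equation}
We make three assumptions.

(S1) \emph{The star is gaseous.} The functions $P_0$ and $\mu_0$ are smooth
and positive for $\nu<\nu_0(R)$ and vanish for $\nu\ge\nu_0(R)$, and $\mu_0$
is Lipschitz continuous. Near each interior state, $(\mu,P)$ are state
variables of the fluid and $\Pi$ is a smooth positive function of them.

(S2) \emph{The star is stably stratified:} $\cN\ge c\sigma>0$ inside it. This
is a strict form of the Schwarzschild criterion.

(S3) \emph{The star is radially stable:} $U>0$ for every spherically symmetric
perturbation that satisfies Eq.~(\ref{constraint}), has finite norm
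(\ref{norm}), and is not pure gauge. This is Chandrasekhar's
criterion~\cite{chandra}.

YKS use $P\propto\rho^{1+1/n}$ and $\mu=\rho+P/(\Gamma-1)$ with constant
$\Gamma$. Then $\rho\sim(\nu_0(R)-\nu)^n$ at the surface and
$\cN=(w\rho/P)[n/(n+1)-1/\Gamma]$. Thus (S1) and (S2) hold for $n\ge1$ and
$\Gamma>1+1/n$. Assumption (S3) holds, for instance, if
\begin{equation}
3\Gamma-4>r\nu'+\frac{6\Gamma P}{w}+(3\Gamma-2)\frac{4\pi r^3P}{m+4\pi r^3P}
\label{radial}
\end{equation}
throughout the star. Indeed, this inequality says that $r^2e^{-\nu}\xi^r=r^3$
is a positive strict supersolution of the radial pulsation
equation~\cite{mtw} at zero frequency. For $1\le n\le3$ it is satisfied at all
sufficiently small central densities. The theorem needs only (S3), not
Eq.~(\ref{radial}).

\subsection{The seed field}

On the spherical star, let $B_1$ be the field (\ref{ansatz}) with
$\Psi=\psi(r)\sin^2\theta$. With $dr_*=e^{\lambda-\nu}dr$, its current
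function $j=j_1(r)$ is given by the Grad--Shafranov equation
\begin{equation}
\mathcal L\psi\equiv\frac{d^2\psi}{dr_*^2}-\frac{2V^2}{r^2}\psi+L^2\psi
=r^2Vj_1 .
\label{GS}
\end{equation}
We call $(\psi,L)$ \emph{admissible} if $L\ne0$ and the following conditions
hold for some $R_b<R$ and some integer $N\ge6$:

(M1) For $r\le R_b$, $\psi$ equals $r^2(R_b^2-r^2)^N$ times a smooth positive
function of $r^2$. For $r\ge R_b$ it vanishes.

(M2) $j_1>0$ for $0\le r<R_b$.

\noindent
It follows that $j_1/(R_b^2-r^2)^{N-2}$ is smooth and positive on the closed
ball $r\le R_b$.

\medskip\noindent
{\bf Theorem.} \emph{Let the spherical star satisfy {\rm(S1)--(S3)} and let
$(\psi,L)$ be admissible. There are $\epsilon_0>0$ and $c>0$ such that the
following holds for $0<\epsilon<\epsilon_0$.}

\emph{{\rm(i)} The Einstein--magnetohydrodynamic equations have an exact
static, axisymmetric, asymptotically flat solution describing a stably
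stratified star without current sheets, with $\bg=\bg_0+O(\epsilon^2)$ and
$B=\epsilon B_1+O(\epsilon^3)$.}

\emph{{\rm(ii)} Every perturbation of this solution that obeys
Eq.~{\rm(\ref{constraint})} satisfies}
\begin{equation}
U(k,\xi)\ge c\,\inf_X\|(k+\Lie_Xg,\xi-X)\|^2 ,
\label{main}
\end{equation}
\emph{where the infimum is over gauge transformations.}
\medskip

By conservation of $\mathcal K+U$, the kinetic energy and the perturbations of
the metric, density, pressure, and magnetic field stay bounded for all time,
modulo gauge. In particular, there is no growing mode of finite energy.

\section{Two energy inequalities on the spherical star}
\label{sec:ineq}

All coefficients in this section are those of the spherical star.

\subsection{Fluid and gravitational field}
\label{sec:grav}

We introduce
\begin{equation}
\chi_1=\frac{w_0Y-\Pi_0\Theta}{\sqrt{\Pi_0}},\qquad \chi_2=\sqrt{\cN}\,Y .
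\label{chi}
\end{equation}
By (S2), $|\chi|^2$ is comparable to $\Pi_0\Theta^2+\sigma Y^2$. For $B=0$,
Eqs.~(\ref{U}) and (\ref{constraint}) become
\begin{equation}
U_0=G_0(k)+\frac12\int V|\chi|^2dv,\qquad
\frac{\delta\mathcal R}{16\pi}=\delta\mu
=\frac{w_0}{\sqrt{\Pi_0}}\chi_1+\sqrt{\cN}\chi_2 .
\label{U0}
\end{equation}
York's decomposition~\cite{york} of $k/\Phi^2$ is an algebraic splitting in
Fourier space. It gives a field $X\in\mathcal X$, bounded by
$C\|\partial k\|_{L^2}$, that transforms $k$ to
\begin{equation}
k=\Phi^2\tau+\phi g_0,\qquad \tau_{ii}=0,\qquad\partial_i\tau_{ij}=0 .
\label{TT}
\end{equation}

\medskip\noindent
{\bf Lemma 1.} \emph{Let $k\in\dot H^1$ have the form {\rm(\ref{TT})} and let
$\chi\in L^2$ be supported in the star. Suppose that they satisfy the
constraint in Eq.~{\rm(\ref{U0})} and have no spherically symmetric part. Then}
\begin{equation}
U_0\ge G_0(k)+\int_{r<R}\frac{V\,\delta\mu^2}{2\sigma}dv\ge0 .
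\label{AL}
\end{equation}
\emph{If the middle expression vanishes, then $k=\Lie_Xg_0$ for a constant
vector $X$. If $U_0=0$, then in addition $\chi$ is that of $\xi=-X$.}
\medskip

This is the relativistic counterpart of the Antonov--Lebovitz
theorem~\cite{lebovitz}, a question studied in Ref.~\cite{di}. It serves here
only as a tool, and we prove it in the form we need. The first inequality,
with its equality case, is the Cauchy--Schwarz inequality
$\delta\mu^2\le\sigma|\chi|^2$. For the second we foliate space by spheres, as
in Geroch's argument for positive mass~\cite{geroch}. Different harmonics
decouple, so we take a single one. Let $\cY$ be the normalized spherical
harmonic, $\Lambda=l(l+1)\ge2$, and
\begin{equation}
A=e^{-2\lambda},\qquad p=r\nu',\qquad u=\frac{6m}{r}-8\pi r^2\mu .
\end{equation}
For $r>0$ we have $p>0$, and $u>0$ because $\mu$ decreases outward. A dot
denotes $r\,d/dr$. The TOV equations give
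\begin{equation}
8\pi r^2P=A(1+2p)-1,\qquad
\frac{d}{dr}\,\frac{re^{\nu+\lambda}}{1+p}
=e^{\nu+\lambda}\frac{A^{-1}+2p^2}{(1+p)^2}.
\label{TOV}
\end{equation}

Suppose first that $k$ is smooth with compact support in $0<r<\infty$, and
define $\delta\mu=\delta\mathcal R/16\pi$. Diffeomorphisms tangent to the
spheres leave the functional (\ref{defG}) unchanged. We may therefore
represent $k$ by a family of metrics in which the spheres have area element
$r^2d\Omega$. Let $e^{\lambda+a}$ be the lapse of this foliation, $K_G$ the
Gauss curvature, $\Sigma$ the trace-free second fundamental form, and
$H=e^{-\lambda-a}(2+\upsilon)/r$ the mean curvature. With $\partial_n$ the
normal derivative and $\Delta_\parallel$ the Laplacian of the sphere,
\begin{equation}
\mathcal R=2K_G-2e^{-a}\Delta_\parallel e^{a}-2\partial_nH
-\tfrac32H^2-|\Sigma|^2 .
\label{gauss}
\end{equation}
Integrating the term $\partial_nH$ by parts, we find that $16\pi$ times the
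functional (\ref{defG}) equals, up to a constant,
\begin{equation}
\int e^{\nu+\lambda}\Bigl\{e^ar^2\bigl(|\Sigma|^2-2K_G-16\pi P\bigr)
-Ae^{-a}\bigl[\tfrac12(2+\upsilon)^2+2p(2+\upsilon)\bigr]\Bigr\}dr\,d\Omega .
\label{foliated}
\end{equation}
Here $\oint r^2K_Gd\Omega=4\pi$ and $\oint\upsilon\,d\Omega=0$ hold exactly.

For axial parity, $a$, $\upsilon$, and $\delta K_G$ vanish at first order, so
$16\pi G_0=\int V|\Sigma|^2dv\ge0$. This extends to $\dot H^1$ by continuity.
It vanishes only if $k$ is generated by a tangential vector field.

For polar parity, let $a$, $h=\upsilon/2-a$, and $\kappa$ denote the
coefficients of $\cY$ in $a$, $\delta\ln H$, and $r^2\delta K_G$. The
tangential shift is $(\upsilon/r\Lambda)\nabla\cY$. If the metric of the
sphere changes by $2r^2\varsigma$ times the trace-free Hessian of $\cY$, then
$\kappa=\Lambda(\Lambda-2)\varsigma/2$, and $\Sigma$ is
$e^{-\lambda}(\dot\varsigma-\upsilon/\Lambda)/r$ times that Hessian. Putting
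$s=\Lambda(\Lambda-2)(\dot\varsigma-\upsilon/\Lambda)/2$, we have
\begin{equation}
\dot\kappa=s+(\Lambda-2)(a+h).
\label{kdot}
\end{equation}
We expand Eq.~(\ref{gauss}) to first order and Eq.~(\ref{foliated}) to second
order. With $r^2\partial_nH=u-2$ in the background and the first of
Eqs.~(\ref{TOV}), we obtain
\begin{align}
8\pi r^2\delta\mu&=\kappa+(\Lambda-2+u)a-2A\dot h-(6A+u-2)h,
\label{dmu}\\
8\pi G_0&=\int e^{\nu+\lambda}\Bigl[\frac{As^2}{\Lambda(\Lambda-2)}
-a\kappa+2Apah-Ah^2\Bigr]dr .
\label{G0}
\end{align}
For $l=1$ we have $\kappa=0$, and the term with $s$ is absent.

At an arbitrary metric, the variation of the functional (\ref{defG}) along
$\Lie_Xg$ is $\int X(V)(\mathcal R/16\pi-\mu)dv$, because
$d(VP)=-\mu\,dV$. Linearizing this gives
\begin{equation}
G_0(k+\Lie_Xg_0)=G_0(k)
+\int V\bigl[X(\nu)\,\delta\mu-\tfrac12\sigma X(\nu)^2\bigr]dv .
\label{Ggauge}
\end{equation}
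The field $X=\hat X(r)\cY\,r\partial_r$ changes $\kappa$ by
$(\Lambda-2)\hat X$ and $h$ by $(\Lambda-2+u)\hat X/2A$. We choose
\begin{equation}
\hat X=\frac{\kappa-2A(1+p)h}{(\Lambda-2)p+(1+p)u},
\label{Xhat}
\end{equation}
whose denominator is positive. The transformed amplitudes, marked by tildes,
then satisfy $\tilde\kappa=2A(1+p)\tilde h$. For $l=1$ this means
$\tilde h=0$, so $G_0(k+\Lie_Xg_0)=0$. For $l\ge2$ the two middle terms of
Eq.~(\ref{G0}) add up to $-2A\tilde a\tilde h$. We eliminate $\tilde a$ by
Eq.~(\ref{kdot}) and integrate the term $\tilde\kappa\dot{\tilde\kappa}$ by
parts, using the second of Eqs.~(\ref{TOV}). The result is
\begin{equation}
8\pi G_0(k+\Lie_Xg_0)=\frac1{\Lambda-2}\int e^{\nu+\lambda}
\Bigl[\frac A\Lambda(\tilde s+\Lambda\tilde h)^2
+4A^2p^2\tilde h^2\Bigr]dr .
\label{squares}
\end{equation}
By continuity, these identities hold for compactly supported $k\in H^1$ with
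$\delta\mu\in L^2$. Indeed, Eqs.~(\ref{kdot}) and (\ref{dmu}) then put
$\kappa$, $h$, and $\hat X$ in $H^1$.

To remove the support condition, we cut $k$ off on dyadic shells tending to
$r=0$ and $r=\infty$. By Hardy's inequality the truncations converge in
$\dot H^1$, and their $\kappa$, $h$, and $r^2\delta\mu$ converge in $L^2(dr)$.
For $l\ge2$, Eq.~(\ref{Xhat}) gives $|p\hat X|\le C(|\kappa|+|h|)$, so the
right-hand side of Eq.~(\ref{Ggauge}) converges. Fatou's lemma yields
\begin{equation}
G_0(k)+\int_{r<R}\frac{V\delta\mu^2}{2\sigma}dv\ge
\int_{r<R}\frac{V[\delta\mu-\sigma X(\nu)]^2}{2\sigma}dv+\mathcal S ,
\label{AL2}
\end{equation}
where $8\pi\mathcal S$ is the right-hand side of Eq.~(\ref{squares}).

For $l=1$ the bound on $p\hat X$ holds away from the center. Hence
Eq.~(\ref{AL2}), with $\mathcal S=0$, holds whenever $k$ vanishes near $r=0$.
For general $k$ we have $\tau=0$, and the constraint puts $\phi$ in $H^2$ near
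the center. Since $\phi$ has zero mean on spheres, Hardy's inequality gives
$\phi/r^2,\ \partial\phi/r\in L^2$ there. The truncations of $\phi$ at the
center thus converge in $H^2$, and Eq.~(\ref{AL2}) follows again. This proves
Eq.~(\ref{AL}).

If equality holds, the transformed $\delta\mu$, $h$, $\kappa$, and $s$ vanish,
and so does $\tilde a$ by Eq.~(\ref{dmu}). For either parity, then,
$k=\Lie_Xg_0$ on $r>0$ for some $X$ of the given harmonic type. The condition
$\partial_i\tau_{ij}=0$ is a system of ordinary differential equations of
Euler type for $X$. So $\tau$ is a finite sum of powers of $|\mathbf x|$,
possibly with logarithms, and it lies in $\dot H^1$ only if it is zero. Thus
$X$ is a conformal Killing field of flat space. Dilations and special
conformal transformations are excluded by $\phi\in L^6$, and rotations act
trivially. Only translations remain, which proves Lemma~1.

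\subsection{Magnetic field}
\label{sec:mag}

Let $Q\in L^2(\mathbb R^3)$ be divergence free and supported in $r\le R_b$.
Its helicity is $\mathcal H(Q)=\int\mathsf a\wedge d\mathsf a$, where
$d\mathsf a=i_Qdv$. Let $Q_\perp=r^2e^\lambda Q^r$ be its flux per unit solid
angle. Section~\ref{sec:stab} will lead to the form
\begin{equation}
2U_B(Q)=\int\Bigl(V|Q|^2+\frac{j_1}{2\psi}Q_\perp^2\Bigr)dv-L\mathcal H(Q).
\label{UB}
\end{equation}

\medskip\noindent
{\bf Lemma 2.} \emph{$U_B(Q)\ge0$. If $U_B(Q)=0$ and
$\oint Q_\perp\cos\theta\,d\Omega=0$ for almost every $r$, then $Q$ is an
infinitesimal rigid rotation of $B_1$.}
\medskip

To see this, expand
$\mathsf a=\sum_{l\ge1,m}(\alpha\,{*d\cY}+\beta\,\cY\,dr_*)$, where $*$ is the
Hodge operator of the unit sphere. Then
\begin{gather}
Q_\perp=-\sum\Lambda\alpha\cY,\qquad
\mathcal H=-2\sum\Lambda\int\alpha\beta\,dr_*,\nonumber\\
\int V|Q|^2dv=\sum\Lambda\int\Bigl[\Bigl(\frac{d\alpha}{dr_*}\Bigr)^2
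+\frac{\Lambda V^2}{r^2}\alpha^2+\beta^2\Bigr]dr_* .
\end{gather}
Each $\alpha$ is in $H^1$ and vanishes at $r=0$ and $r=R_b$. We define
\begin{equation}
W=\frac{V^2}{r^2}+\frac{r^2Vj_1}{2\psi}>0 ,
\end{equation}
so that Eq.~(\ref{GS}) reads $d^2\psi/dr_*^2=(2W-L^2)\psi$. It follows that
\begin{align}
2U_B&=\sum\Lambda\int\Bigl[\Bigl(\frac{d\alpha}{dr_*}\Bigr)^2
+(\Lambda W-L^2)\alpha^2+(\beta+L\alpha)^2\Bigr]dr_*\nonumber\\
&=\sum\Lambda\int\Bigl[\psi^2\Bigl(\frac{d}{dr_*}\frac\alpha\psi\Bigr)^2
+(\Lambda-2)W\alpha^2+(\beta+L\alpha)^2\Bigr]dr_* .
\label{UBsq}
\end{align}
The second line is an integration by parts for compactly supported $\alpha$.
It extends to all $\alpha$ by Hardy's inequality, because $W$ and
$(\psi'/\psi)^2$ grow only as the inverse square of the distance to the
endpoints.

The form vanishes only if $l=1$, $\alpha\propto\psi$, and $\beta=-L\alpha$.
These are the fields $B_1$ with arbitrary amplitude and axis. The condition on
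$Q_\perp$ removes the one with axis $z$. The other two are rotations of $B_1$,
which proves Lemma~2.

\section{Construction of the exact equilibria}
\label{sec:exist}

We call a tensor \emph{symmetric} if it is invariant under rotations about the
$z$ axis and under the half-turn about the $x$ axis. Symmetric tensors have no
$l=1$ part. Fix $\gamma=1/4$ and a closed ball $\mathcal B$ with areal radius
between $R_b$ and $R$. To each symmetric static metric close to $\bg_0$ in
$C^{4,\gamma}(\mathcal B)$ we assign a field and a fluid in exact force
balance. We then solve the Einstein equations by a fixed-point argument.

\subsection{Magnetic field}

The magnetized region will be $\cM=\{\omega>0\}$, where
$\omega=\nu_0(R_b)-\nu$. The stability proof requires its boundary to be a
level surface of $\nu$. Building $\Psi$ directly from $\omega$ would cost a
derivative, so we use a defining function that is smooth in the interior.

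Let $\varrho_0=|\mathbf x|_b^2-|\mathbf x|^2$, where $|\mathbf x|_b$ is the
isotropic radius of the sphere $r=R_b$. Write
$\psi=|\mathbf x|^2\varrho_0^Nb_*$, with $b_*$ smooth and positive on a
slightly larger ball. Let $\varrho$ solve the flat Poisson equation
$\Delta\varrho=-6$ in $\cM$, with $\varrho=0$ on $\partial\cM$. Then
$\varrho>0$ in $\cM$, and Schauder estimates give
$\|\varrho-\varrho_0\|_{C^{4,\gamma}}\le C\|\nu-\nu_0\|_{C^{4,\gamma}}$.
Interior estimates for harmonic functions give
$|\partial^{4+i}\varrho|\le C\varrho^{\gamma-i}$ for $i=1,2$. Hence
$\varrho\,\partial\varrho\in C^{4,\gamma}(\overline\cM)$. Since $N\ge6$, the
function $b=\varrho^Nb_*$, extended by zero, is bounded in $C^{5,\gamma}$.

We now set
\begin{equation}
\Psi=\epsilon\varpi^2b,\qquad i_{B_P}dv=d(\Psi\,d\varphi),\qquad
B=B_P+\frac{L\Psi/V-B_P\cdot\eta}{|\eta|^2}\,\eta .
\label{defB}
\end{equation}
This field is divergence free and satisfies Eq.~(\ref{ansatz}). It is regular
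on the axis. Indeed, an axisymmetric field has the H\"older regularity of its
restriction to the plane $y=0$, and on that plane the last term is
$(\epsilon Lxb/V-B_P\cdot\partial_y)\,\partial_y/g_{yy}$. Thus $B=O(\epsilon)$
in $C^{4,\gamma}$ and $f=O(\epsilon^2)$ in $C^{3,\gamma}$. The half-turn
reverses $B$, so $f$ and the magnetic stress are symmetric. By
Eq.~(\ref{current}), $f(\eta)=0$.

\subsection{Pressure and density}

As in Newtonian nonbarotropic models~\cite{mastrano}, we balance the force by
adjusting the pressure and the density independently. With
$P=P_0(\hat\nu)+P_1$ and $w=w_0(\hat\nu)+w_1$, Eq.~(\ref{euler}) becomes
\begin{equation}
dP_1+w_1\,d\nu=f .
\label{balance}
\end{equation}
The restriction of $f$ to each level sphere of $\nu$ is closed, because $f$ is
axisymmetric and $f(\eta)=0$. We define $P_1$ by integrating $f$ on that
sphere from its north pole. The half-turn changes $P_1$ by a constant on each
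sphere, and the constant is zero because the half-turn is an involution. The
form $f-dP_1$ is a multiple of $d\nu$, which defines $w_1$. Both functions are
symmetric and supported in $\overline\cM$. Away from the center, $\nu$ and the
direction of $\mathbf x$ are $C^{4,\gamma}$ coordinates, so
$P_1\in C^{3,\gamma}$ and $w_1\in C^{2,\gamma}$ there.

At the center, let $\nu_T$ and $f_T$ be the Taylor polynomials of $\nu$ and
$f$, of degrees four and three. By symmetry they are a polynomial and a
polynomial one-form in the variables $(\varpi^2,z^2)$. The pair
$(\varpi^2,\nu_T)$ is an analytic coordinate system in that plane. Integration
in $\varpi^2$ at fixed $\nu_T$ gives analytic functions with
$dP_T+w_Td\nu_T=f_T$ and $P_T=0$ on the axis. The remaining force
$f-dP_T-w_Td\nu$ is of class $C^{3,\gamma}$ and has vanishing three-jet.

Now rescale the shell $|\mathbf x|\sim\ell$ to unit size. The function
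$[\nu-\nu(0)]/\ell^2$ is uniformly close to a positive multiple of
$|\mathbf x|^2$, and the remaining force is $O(\ell^{4+\gamma})$ in
$C^{3,\gamma}$. The estimate away from the center then gives
$P_1-P_T=O(\ell^{4+\gamma})$ and $w_1-w_T=O(\ell^{2+\gamma})$ in the rescaled
$C^{2,\gamma}$ norm. Therefore, including the center,
\begin{equation}
\|P_1\|_{C^{2,\gamma}}+\|w_1\|_{C^{2,\gamma}}\le C\|f\|_{C^{3,\gamma}} .
\end{equation}

Let $T_0[\bg]$ be the stress-energy tensor of the fluid with density
$\mu_0(\hat\nu)$ and pressure $P_0(\hat\nu)$. Let $T_1[\bg]$ be that of the
field $B$ together with the corrections $P_1$ and $w_1$. Each is divergence
free with respect to $\bg$. Moreover,
$\|T_1[\bg]\|_{C^{2,\gamma}}\le C_1\epsilon^2$ uniformly on a fixed
neighborhood of $\bg_0$.

\subsection{Einstein equations}

We solve gauge-fixed equations and recover the gauge condition from the
Bianchi identity, as is done for static elastic bodies in Ref.~\cite{abs}. We
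use the weighted Sobolev spaces $W^{i,4}_\delta$ of Ref.~\cite{bartnik}, whose
elements behave at most like $r^\delta$, and the following standard
facts~\cite{lm,bartnik}. Let $-1<\delta<0$. A homogeneous second-order
elliptic system with constant coefficients on $\mathbb R^3$ is an isomorphism
$W^{2,4}_\delta\to W^{0,4}_{\delta-2}$. An elliptic system asymptotic to it is
Fredholm between the same spaces.

For a time-independent spatial vector field put $\mathsf DX=\Lie_X\bg_0$, and
let $\mathsf D^*$ be the formal adjoint. The inner product defined by $\bg_0$
is positive on static tensors, since they have no time-space components. The
trace-free spatial part of $\mathsf DX$ is $\Phi^2$ times the flat conformal
Killing operator. A Fourier transform therefore gives
\begin{equation}
\|\partial X\|_{L^2}\le C\|\mathsf DX\|_{L^2},\qquad X\in\dot H^1 .
\label{korn}
\end{equation}
For a given symmetric static source $T$, consider
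\begin{equation}
\frac1{8\pi}\mathrm{Ein}(\bg)-T_0[\bg]+\mathsf D\mathsf D^*(\bg-\bg_0)=T .
\label{reduced}
\end{equation}
The left-hand side is a $C^1$ map of small symmetric
$\bg-\bg_0\in W^{2,4}_{-3/4}$ into $W^{0,4}_{-11/4}$. Here we use that
$\sigma$ is bounded, and is continuous except on the stellar surface, which
has measure zero.

The linearization at $\bg_0$ is elliptic. Indeed, the symbol of the linearized
Einstein tensor at a spatial covector is self-adjoint, and its kernel is the
range of the symbol of $\mathsf D$. Deforming the coefficients to their flat
values through spherically symmetric ones shows that the index is zero.

We check that the kernel is trivial. Let $\delta\bg=(k,\delta\nu)$ belong to
it. The linearized Bianchi identity gives
$\mathsf D^*\mathsf D\mathsf D^*\delta\bg=0$, so $\mathsf D^*\delta\bg=0$ by
Eq.~(\ref{korn}). Thus $\delta\bg$ solves the linearized static equations with
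$\delta\mu=-\sigma[\delta\nu-\delta\nu(0)]$. Its spherical part leaves the
central pressure unchanged. It is pure gauge by uniqueness for the linearized
TOV equations.

For the nonspherical part, we contract the spatial equations with $k$ and
integrate. This gives $2G_0(k)=\int V\delta\nu\,\delta\mu\,dv$, so the middle
expression in Eq.~(\ref{AL}) vanishes. That expression is gauge invariant by
Eq.~(\ref{Ggauge}), and Lemma~1 gives $k=\Lie_Xg_0$ with $X\in\mathcal X$. The
function $V[\delta\nu-X(\nu)]$ vanishes in the star by the constraint. Outside
it is harmonic and decays, so it vanishes there too.

Altogether $\delta\bg=\mathsf DX$, where $X=O(r^{1/2})$ and
$\mathsf D^*\mathsf DX=0$. By averaging we may take $X$ symmetric. The
coefficients of $\mathsf D^*\mathsf D$ approach their flat values at relative
order $1/r$. We move the difference to the right-hand side and apply the flat
isomorphism twice. This shows that $X$ is a constant vector plus an element of
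$W^{2,4}_{-3/4}$, and the constant vanishes by symmetry. An integration by
parts now gives $\delta\bg=\mathsf DX=0$.

By the inverse function theorem, Eq.~(\ref{reduced}) has a unique small
solution $\bg[T]$, which depends continuously on $T$. The function $\mu_0$ is
smooth inside the star, so interior Schauder estimates give
\begin{equation}
\|\bg[T]-\bg_0\|_{W^{2,4}_{-3/4}}+\|\bg[T]-\bg_0\|_{C^{4,\gamma}(\mathcal B)}
\le C\|T\|_{C^{2,\gamma}}
\label{gest}
\end{equation}
for $T$ supported in $\mathcal B$. The symmetric static sources supported in
$\mathcal B$ with $\|T\|_{C^{2,\gamma}}\le C_1\epsilon^2$ form a compact
convex subset of $C^0$. For small $\epsilon$, the map $T\mapsto T_1[\bg[T]]$
sends this set into itself. It is continuous, because each step of the
construction has a unique result and obeys uniform H\"older bounds. By
Schauder's theorem it has a fixed point.

At the fixed point, put $X=\mathsf D^*(\bg-\bg_0)\in\dot H^1$. The
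$\bg$-divergence of Eq.~(\ref{reduced}) gives $\dvg_{\bg}\mathsf DX=0$. We
contract this with $X$ and use Eqs.~(\ref{korn}) and (\ref{gest}) and Hardy's
inequality. The result is
$\|\mathsf DX\|_{L^2}^2\le C\epsilon^2\|\mathsf DX\|_{L^2}^2$. Hence $X=0$,
and the full Einstein equations hold.

The solution is stably stratified, since
$dP\cdot(d\mu-w\,dP/\Pi)=w\cN|d\nu|^2[1+O(\epsilon^2)]$. This proves part~(i).
The magnetic stress has mixed meridional-azimuthal components, so the
spacetime is not circular.

\section{Stability of the stars}
\label{sec:stab}

\subsection{Reduction of the energy}

Horizontal displacements cost no fluid energy. We must therefore follow
precisely how they enter Eq.~(\ref{U}). We use $\nu$ and $z$ as variables on
the meridional half-plane. Since $\varpi^{-1}\partial_\varpi\nu\ge c$ in
$\cM$, every axisymmetric function $\vartheta$ satisfies
$d\vartheta=\vartheta_{,\nu}d\nu+\vartheta_{,z}dz$, with coefficients bounded
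by its $C^2$ norm. This holds on the axis and at the center as well. We define
\begin{equation}
Z=\xi(z),\qquad j\,i_\eta dv=\varkappa\,dz\wedge d\nu,\qquad
\varkappa=\frac{j\sqrt{\det g}}{\varpi^{-1}\partial_\varpi\nu},
\end{equation}
and write $B^\nu=B(\nu)$, $Q^\nu=Q(\nu)$, and similarly for $z$.

The ratio $\varrho/\omega$ differs from its spherical value by $O(\epsilon^2)$
in $C^{3,\gamma}(\overline\cM)$. From Eqs.~(\ref{current}) and (\ref{defB}) we
get
\begin{equation}
B^\nu=\epsilon\,\omega^Nb_1,\qquad B^z=\epsilon\,\omega^{N-1}b_2,\qquad
\varkappa=\epsilon\,\omega^{N-2}b_3 .
\label{orders}
\end{equation}
Here $b_1,b_2\in C^2$ and $b_3\in C^1$ differ from their spherical values by
$O(\epsilon^2)$ in these norms. The first relation contains the full power
$\omega^N$ because $B^\nu dv=d\nu\wedge d(\Psi d\varphi)$ and
$d\nu\wedge d\omega=0$. This is the reason for our choice of $\cM$. On the
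spherical star,
\begin{equation}
\frac{(B^\nu)_{,z}}{\epsilon}=\frac{2\psi\nu'}{r^2e^\lambda|\mathbf x|},\qquad
\frac\varkappa\epsilon=\frac{j_1r^2e^\lambda}{|\mathbf x|\,\nu'} .
\label{sphvalues}
\end{equation}
By (M1) and (M2), therefore, $b_{1,z}\ge c$ and $b_3\ge c$ on $\overline\cM$
for small $\epsilon$.

We put $\zeta=\epsilon\,\omega^{N-1}Z$ in $\cM$ and $\zeta=0$ elsewhere. With
$\chi$ defined by Eq.~(\ref{chi}) and extended by zero, we collect the
variables as
\begin{equation}
\bq=(k,\chi,Q,\zeta)\in\dot H^1\times L^2\times L^2\times L^2 .
\end{equation}
The norm $\|\bq\|$ dominates the norm (\ref{norm}). It also controls $k$, $Y$,
and $\dvg\xi$ in $L^2(\cM)$.

Consider first the fluid terms. By Eq.~(\ref{current}),
$|f(\xi)|\le C\epsilon(|Y|+|\zeta|)$. Equation~(\ref{euler}) gives
$P_{,z}=-j\Psi_{,z}/V$ and $dw\wedge d\nu=-d(j/V)\wedge d\Psi$. Since
$|d\Psi|\le C\epsilon\varpi\omega^{N-1}$ and $|dz\wedge d\nu|\ge c\varpi$, it
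follows that $|\mu_{,z}|\le C\epsilon^2\omega^{N-1}$. Hence
\begin{equation}
|\xi(\mu)+\sigma Y|\le C\epsilon(|Y|+|\zeta|)\quad\text{in }\cM .
\end{equation}
Also $w-w_0$ and $\Pi-\Pi_0$ are $O(\epsilon^2)$ in $\cM$. Outside $\cM$ all
these differences vanish. The second line of Eq.~(\ref{U}) is thus
$O(\epsilon)\|\bq\|^2$, and the fluid integral equals $\int V|\chi|^2dv$ up to
the same error. The constraint takes the form given in Eq.~(\ref{U0}), with the
coefficients evaluated on the magnetized star and an error
$O(\epsilon)\|\bq\|$ in $L^2(\cM)$.

For the current term, Eq.~(\ref{current}) gives
\begin{equation}
-\int\xi\cdot(J\times Q)\,dv=-L\mathcal H(Q)
+\int\varkappa\,(YQ^z-ZQ^\nu)\,dv .
\end{equation}
The components of $Q=[B,\xi]-B\dvg\xi$ are
\begin{equation}
Q^\nu=B(Y)-\xi(B^\nu)-B^\nu\dvg\xi,\qquad
Q^z=B(Z)-\xi(B^z)-B^z\dvg\xi .
\label{induction}
\end{equation}
We substitute the first relation, integrate $\varkappa ZB(Y)$ by parts, and
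eliminate $B(Z)$ with the second. This yields the exact identity
\begin{align}
\int\varkappa(YQ^z-ZQ^\nu)dv=\int\Bigl\{&\varkappa(B^\nu)_{,z}Z^2
+2\varkappa YQ^z
+\bigl[B(\varkappa)+\varkappa(B^\nu)_{,\nu}+\varkappa(B^z)_{,z}\bigr]YZ
\nonumber\\
&+\varkappa(B^z)_{,\nu}Y^2+\varkappa(B^\nu Z+B^zY)\dvg\xi\Bigr\}dv .
\end{align}
The first term is $b_3b_{1,z}\zeta^2$, which is positive. By
Eq.~(\ref{orders}) and $|B|\le C\epsilon\omega^{N-1}$, all the others
contribute $O(\epsilon)\|\bq\|^2$. Finally, Eq.~(\ref{gest}) implies
$G-G_0=O(\epsilon^2)$ as forms on $\dot H^1$. We conclude that
\begin{equation}
U=U_*(\bq)+O(\epsilon)\|\bq\|^2,\qquad
U_*=U_0(k,\chi)+\frac12\int\bigl(V|Q|^2+b_3b_{1,z}\zeta^2\bigr)dv
-\frac L2\mathcal H(Q).
\label{Ustar}
\end{equation}
All coefficients in $U_*$ take their spherical values, with $b_3b_{1,z}$
continued as a positive function beyond $R_b$. The helicity is understood as a
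function of the two-form $i_Qdv$.

\subsection{Proof of coercivity}

We prove Eq.~(\ref{main}) with the stronger norm $\|\bq\|$. Suppose that it
fails. Then there are $\epsilon_i\to0$ and perturbations $\bq_i$ with
$\limsup U\le0$, such that the infimum of $\|\bq_i\|$ over gauge
transformations is one. We choose representatives with $\|\bq_i\|\le2$. A
further gauge transformation, bounded in $\mathcal X$, keeps $\bq_i$ bounded
and brings $k_i$ to the form (\ref{TT}) up to $O(\epsilon_i^2)$. Along a
subsequence, $\bq_i$ converges weakly to some $\bq=(k,\chi,Q,\zeta)$.

The coefficients $w_0/\sqrt{\Pi_0}$ and $\sqrt\cN$ are bounded by
$\sqrt\sigma$ and converge almost everywhere. Hence $(k,\chi)$ satisfies the
constraint in Eq.~(\ref{U0}). In the gauge (\ref{TT}),
\begin{equation}
\delta\mathcal R=-2\Phi^{-2}\Delta\phi+\cdots,\qquad
16\pi G_0=\int V\Phi\bigl(\tfrac14|\partial\tau|^2
-\tfrac12|\partial\phi|^2\bigr)d^3x+\cdots .
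\end{equation}
The omitted terms have one or two derivatives fewer, with bounded coefficients
that are $O(r^{-2})$ or $O(r^{-3})$, respectively. By Rellich's theorem and
Hardy's inequality, they define a compact operator $\dot H^1\to\dot H^{-1}$
and a weakly continuous form. The constraint therefore shows that
$\phi_i\to\phi$ strongly in $\dot H^1$. The helicity is also weakly
continuous, because the Biot--Savart operator is compact on fields supported
in a fixed ball. The remaining terms of $U_*$ are positive definite in
$(\tau,\chi,Q,\zeta)$. Consequently,
\begin{equation}
0\ge\limsup U_*(\bq_i)\ge U_*(\bq)+c\limsup\|\bq_i-\bq\|^2 .
\label{lsc}
\end{equation}

We next identify $U_*(\bq)$. On compact subsets of $r<R_b$, $\epsilon_iZ_i$
converges weakly to $Z_*=\omega^{1-N}\zeta$, while $Y_i$ and $\dvg\xi_i$ stay
bounded in $L^2$. The first of Eqs.~(\ref{induction}) thus passes to the limit
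in the sense of distributions and gives
\begin{equation}
Q^\nu=-(B_1^\nu)_{,z}\,Z_* .
\label{limitind}
\end{equation}
With Eq.~(\ref{sphvalues}) we find $b_3b_{1,z}\zeta^2=j_1Q_\perp^2/2\psi$.
Therefore
\begin{equation}
U_*(\bq)=U_0(k,\chi)+U_B(Q).
\end{equation}

Two further properties of the limit follow from the identity
\begin{equation}
\int\bigl(\vartheta_{,\nu}Y_i+\vartheta_{,z}Z_i+\vartheta\dvg\xi_i\bigr)dv=0,
\end{equation}
which holds for smooth $\vartheta(\nu,z)$ supported inside the star. First
take $\vartheta=\vartheta(\nu)$. Let $Y$ and $\Theta$ be defined from the
limit $\chi$ by Eq.~(\ref{chi}). The identity says that their spherical parts
come from the radial displacement $\xi^r=Y/\nu'$. Thus (S3) applies to the
spherical part of $(k,\chi)$, and Lemma~1 applies to the rest. Next take
$\vartheta=z^2\vartheta_1(\nu)$, supported in $r<R_b$, and multiply by
$\epsilon_i$. The limit is $\oint zZ_*d\Omega=0$ for almost every $r$. By
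Eq.~(\ref{limitind}), this is the condition on $Q_\perp$ in Lemma~2.

We conclude that $U_0\ge0$ and $U_B\ge0$. By Eq.~(\ref{lsc}) both vanish, and
$\bq_i\to\bq$ strongly. By (S3) the spherical part of $(k,\chi)$ is pure
gauge. In the gauge (\ref{TT}) its generator can only be a dilation, so it is
zero. By Lemma~1, $(k,\chi)$ is generated by a translation $X_T$. By Lemma~2
and Eq.~(\ref{limitind}), there is a rigid rotation $X_R$ with
$Q=\Lie_{X_R}B_1$ and $Z_*=-X_R(z)$.

On the $i$th star, consider the pure gauge perturbation generated by
$X_T+X_R/\epsilon_i$. The translation contributes $O(\epsilon_i)$ to
$(Q,\zeta)$. The rotation contributes $O(\epsilon_i)$ to $(k,\chi)$, because it
preserves $\bg_0$ and $\bg-\bg_0=O(\epsilon_i^2)$. This pure gauge
perturbation therefore converges strongly to $\bq$. Subtracting it from
$\bq_i$ gives representatives whose norms tend to zero. This contradicts the
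normalization and proves part~(ii).

\section{Examples and discussion}
\label{sec:ex}

\subsection{Stars dominated by the toroidal field}

Take any $\psi$ satisfying (M1), for example $\psi=r^2(R_b^2-r^2)^6$. Near
$R_b$ the second derivative dominates in Eq.~(\ref{GS}), so $j_1>0$ there for
every $L$. On the rest of the ball $\psi/r^2\ge c$, so (M2) holds for all
sufficiently large $|L|$. At leading order in $\epsilon$, the poloidal energy
is independent of $L$ and the toroidal energy is proportional to $L^2$. Hence
there are exact, linearly stable stars with an arbitrarily small poloidal
fraction. This is the regime considered perturbatively in Ref.~\cite{y19}. The
threshold $\epsilon_0$ depends on $L$, so there is no conflict with the
instability of purely toroidal fields.

\subsection{The models of Yoshida, Kiuchi, and Shibata}

Up to normalization, the YKS fields are the regular solutions of
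Eq.~(\ref{GS}) with $j_1=wV$ and $\psi(R)=\psi'(R)=0$. They exist for
eigenvalues $0<L_1<L_2<\cdots$. We call such a solution \emph{nodeless} if
$\psi/r^2>0$ for $0\le r<R$.

\medskip\noindent
{\bf Corollary.} \emph{Let the spherical star satisfy {\rm(S1)--(S3)}, and let
$B_{\rm YKS}$ be a nodeless solution with eigenvalue $L$. There is a sequence
of exact stars satisfying Eq.~{\rm(\ref{main})}, all with this value of $L$,
such that $\epsilon_i\to0$, $\bg_i\to\bg_0$, and
$B_i/\epsilon_i\to B_{\rm YKS}$ uniformly.}
\medskip

To prove this, let $\psi_h$ be the regular solution of $\mathcal L\psi_h=0$. A
solution of Eq.~(\ref{GS}) with zero Cauchy data at $R_b$ is regular at the
center if and only if
\begin{equation}
\int_{r<R_b}\psi_h\,r^2Vj_1\,dr_*=0 .
\label{orth}
\end{equation}
Let $R_b\to R$. Multiply $wV$ by a cutoff with values in $[0,1]$ that is
positive for $r<R_b$, equals one outside a shrinking layer, and has a zero of
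order exactly four at $R_b$. Restore Eq.~(\ref{orth}) by adding a multiple of
a fixed interior bump function; this multiple tends to zero. The resulting
solutions vanish to order six at $R_b$, and $\psi/r^2$ converges in $C^1$ to
its YKS value.

These solutions are positive on any fixed compact subset of $0<r<R$, and at the
center in the sense that $\psi/r^2>0$, once $R_b$ is close to $R$. They are
also positive within an $r_*$-distance $\pi/L$ of $R_b$, because by Sturm
comparison the Cauchy kernel of $\mathcal L$ is positive on such an interval.
So they are admissible with $N=6$. We apply the theorem to each of them with a
sufficiently small $\epsilon_i$, and the corollary follows.

YKS report numerically that the solutions with $L_1$, $L_3$, and $L_5$ do not
change sign in their model with $M/R=0.2$. For $L_1$ and $L_3$ we can prove
nodelessness at small compactness. Take $n=1$, $R=1$, and the Newtonian limit,
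in which the solution is elementary~\cite{haskell}. With
$S(t)=t^{-1}\sin t-\cos t$, it is
\begin{equation}
\psi\propto r\sin\pi r+\frac{2\pi S(\pi r)}{L^2-\pi^2}
+\frac{\pi S(Lr)}{L\sin L},\qquad
\cot L=\frac1L+\frac{2L}{L^2-\pi^2}.
\label{newton}
\end{equation}
By the partial fraction expansion of the cotangent, the eigenvalue equation is
$\sum_{i\ge2}(L^2-i^2\pi^2)^{-1}=0$. It has exactly one simple root $L_i$ in
each interval $((i+1)\pi,(i+2)\pi)$, $i\ge1$. Comparing the two sides at the
endpoints gives $2\pi<L_1<7.5$ and $13.8<L_3<9\pi/2$, so $\sin L>0$ in both
cases.

Since $S(t)>0$ for $0<t\le4.4$, all three terms of $\psi$ are positive for
$0<r\le4.4/L$, and $\psi/r^2$ is positive at the center. Sturm comparison
gives $\psi>0$ for $1-\pi/L\le r<1$. For $L_1$ these two intervals overlap.
For $L_3$ it remains to treat $0.3\le r\le0.78$. There
$r\sin\pi r>0.242$, $|S(Lr)|<1.029$, and $1/\sin L<1.026$. The last term of
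$\psi$ is then smaller than $0.241$ in magnitude, so $\psi>0$.

The roots are simple zeros of the integral (\ref{orth}), which depends
continuously on the compactness. The eigenvalues and the nodelessness
therefore persist at small nonzero compactness, where Eq.~(\ref{radial}) also
holds for $\Gamma=2.1$.

For the equation of state of YKS, then, both the first and the third
eigensolution are limits of exact stable stars. The first case supports their
expectation for $L_1$. The second shows that a state of lower energy with the
same baryon mass and helicity need not signal a linear instability. In the
limiting sense of the corollary, the conjecture that all higher-order
solutions are unstable is false. The reason is the term $j_1Q_\perp^2/2\psi$
in Eq.~(\ref{UB}), which comes from the freezing of the radial flux into the
stratified layers and is absent from a comparison at fixed helicity alone. The
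corollary does not assert that every exact continuation of a YKS model is
stable.

\subsection{Scope of the result}

The threshold $\epsilon_0$ comes from a compactness argument, so we obtain no
numerical bound on the field strength. The stability statement is an a priori
bound for solutions of the linearized ideal equations. It does not bound
displacements that leave the physical fields unchanged, and it says nothing
about nonlinear evolution. Nor does it exclude slow resistive instabilities,
such as the one found for Prendergast's field by Kaufman et
al.~\cite{kaufman}. Our stars do not rotate, and like those of YKS they have
no exterior field.

\section{Summary}

We have shown that every stably stratified, radially stable spherical star
obeying (S1) can be given a weak mixed poloidal-toroidal field so that the
Einstein--magnetohydrodynamic equations hold exactly. For dipolar fields with
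positive $\psi$ and $j_1$ as in (M1) and (M2), the resulting stars are
linearly stable against all ideal perturbations of the fluid, the field, and
the metric. The family contains stars with an arbitrarily dominant toroidal
field, and it approximates every nodeless YKS model on such a background.

\end{document}
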